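\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ter}[thm]{Terminology}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
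\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Orb}{\mathrm{Orb}}

\title{On the $K$-theory of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the algebraic $K$-theory spectrum of every connected reductive group $G$ over every field. It is the Galois-equivariant homology of a maximal compact torus of the Langlands dual group, stratified by the centers of the standard Levi subgroups, with coefficients in the $K$-theory of the Tits algebras of $G$. For tori this is the formula of Bai, Carmeli, Juran and Riedel. For simply connected groups of inner type it is the formula of Suslin, Levine and Panin. We derive it from an Eilenberg--Moore formula in equivariant algebraic $K$-theory, valid for non-split groups and arbitrary actions, which extends Merkurjev's comparison theorem. Applications include a presentation of $K_0(G)$, a formula for the $K$-theory of homogeneous varieties, and finite generation of the $K$-groups of reductive group schemes over number rings.
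\end{abstract}

\tableofcontents

\section{Introduction}

Let $T$ be a torus over a field $F$ with character lattice $\Lambda$, split by a finite Galois extension with group $\Gamma$. Bai, Carmeli, Juran and Riedel \cite{BCJR} proved that its $K$-groups are the equivariant homology groups
\begin{equation}\label{eq:torus}
K_*(T)\cong H_*^\Gamma(\Lambda_\RR/\Lambda;K_\Gamma(F)).
\end{equation}
This extends Quillen's computation for $\mathbb G_m$ \cite{Qu} and the description of $K_0(T)$ by Merkurjev and Panin \cite{MP}. For a simply connected semisimple group $G$ of inner type, the work of Suslin \cite{Su}, Levine \cite{Le} and Panin \cite{Pa99} gives an answer of a different shape:
\begin{equation}\label{eq:inner}
K_*(G)\cong\bigoplus_{S\subseteq\Delta}K_{*-|S|}(A_S).
\end{equation}
Here $\Delta$ is the set of simple roots and the $A_S$ are central simple algebras.

We prove a formula for all reductive groups which has \eqref{eq:torus} and \eqref{eq:inner} as its extreme cases.

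\begin{ter}
Reductive groups are connected. The absolute Galois group of $F$ acts on the based root datum of a reductive group $G$, in particular on the character lattice $\Lambda$ and on the set $\Delta$ indexing the simple roots. We fix a finite Galois extension $E/F$ such that this action factors through $\Gamma=\Gal(E/F)$. The field $E$ need not split $G$.
\end{ter}

The two ingredients of \eqref{eq:torus} generalize as follows.
\begin{enumerate}
\item The \emph{topological mirror} of $G$ is again the $\Gamma$-space $\fT=\Lambda_\RR/\Lambda$. It now carries a closed subgroup for each $S\subseteq\Delta$,
\[
\fT_S=\{x\in\fT:\ \langle x,\alpha_i^\vee\rangle=0\in\RR/\ZZ\ \text{ for all } i\in\Delta\setminus S\}.
\]
Thus $\fT$ is a maximal compact torus of the Langlands dual group, and $\fT_S$ is its intersection with the center of the Levi subgroup with simple roots $\Delta\setminus S$.
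\item The coefficients come from the \emph{Tits algebras}. Let $F\subseteq L\subseteq E$ and let $S\subseteq\Delta$ be stable under $\Gal(E/L)$. Let $V_i$ be the fundamental representations of the simply connected cover of $[G,G]$ over a separable closure. Then $\bigotimes_{i\in S}\End(V_i)$ descends canonically to a central simple $L$-algebra $A_{S,L}$.
\end{enumerate}
The pairs $(L,S)$ form a category $\cP$, whose morphisms conjugate by $\Gamma$, shrink $L$ and shrink $S$; see Definition \ref{def:P}. The spectrum $K(A_{S,L})$ is covariant on $\cP$ by restriction of scalars, and the space $\fT_S^{\Gal(E/L)}$ is contravariant. Our main result identifies their homotopy coend.

\begin{thmx}[Theorem \ref{thm:mirror}]\label{A}
For every reductive group $G$ over a field $F$, there is an equivalence of spectra
\[
\int^{(L,S)\in\cP}\Sigma^\infty_+\fT_S^{\Gal(E/L)}\otimes K(A_{S,L})\ \simeq\ K(G).
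\]
\end{thmx}

The left side is built from finitely many spectra $K(A_{S,L})$, one for each cell of an equivariant cell structure on $\fT$ adapted to the $\fT_S$. If $\Delta$ is empty, it is the Bredon homology in \eqref{eq:torus}. Unlike the result of \cite{BCJR}, Theorem \ref{A} does not describe the ring structure. We know of no earlier formula covering general outer forms, or the higher $K$-groups of general non-split semisimple groups that are not simply connected.

In degree zero we obtain an extension of the Merkurjev--Panin presentation from tori to all reductive groups.

\begin{cor}[Corollary \ref{cor:K0}]
The group $K_0(G)$ is generated by the pushforwards $[\cL]_L$ of the line bundles $\cL\in\Pic(G_L)$, for $F\subseteq L\subseteq E$. The relations are
\[
[\cL_{L'}]_{L'}=[L':L]\,[\cL]_L,\qquad d_{J,L}\,[\cL\otimes\cL_J]_L=d_{J,L}\,[\cL]_L.
\]
Here $L\to L'$ runs over $F$-embeddings and $J$ over $\Gal(E/L)$-orbits in $\Delta$. The line bundle $\cL_J$ is attached to the sum of the fundamental weights in $J$, and $d_{J,L}$ is the $L$-dimension of the simple $A_{J,L}$-module.
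\end{cor}

For simply connected groups the coend splits. Write $\Gamma_S$ for the stabilizer of $S$, and $\mathbb S^{\RR S}$ for the sphere of the permutation representation $\RR^S$. Let $\underline K(A_S)$ be the genuine $\Gamma_S$-spectrum with $H$-fixed points $K(A_{S,E^H})$.

\begin{thmx}[Theorem \ref{thm:sc}]\label{B}
Let $G$ be semisimple and simply connected, of inner or outer type, and let $X$ be a $G$-torsor over $F$. Then
\[
K(X)\simeq\bigoplus_{[S]}\bigl(\mathbb S^{\RR S}\otimes\underline K(A_S)\bigr)^{\Gamma_S},
\]
where $[S]$ runs over the $\Gamma$-orbits of subsets of $\Delta$.
\end{thmx}

Both theorems follow from a statement about arbitrary group actions.

\subsection*{The equivariant story}

Call a reductive group \emph{basic} if it is the product of a simply connected semisimple group and a quasi-trivial torus. Every reductive group is a central quotient of a basic one, so every action of a reductive group can be viewed as an action of a basic group.

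The character lattice of a basic group has a basis indexed by a $\Gamma$-set $N\supseteq\Delta$. Its mirror is therefore $(\RR/\ZZ)^N$, with one open cube for each $S\subseteq N$. These cubes, their face maps and their fields of definition form a category $\cJ$; see Definition \ref{def:J}. Write $K'(W/H;A)$ for the $K$-theory of $H$-equivariant coherent sheaves on $W$ with a commuting action of an algebra $A$.

\begin{thmx}[Theorem \ref{thm:main}]\label{C}
Let $G$ be a basic group and $W$ a $G\times G$-scheme of finite type over $F$. Let $G$ act on $W$ diagonally, and let $G^{k+2}$ act through its first and last factors. There are natural equivalences
\[
\colim_{(L,S)\in\cJ}K'(W/G^2;A_{S,L})\ \xrightarrow{\ \sim\ }\ K'(W/G)\ \xleftarrow{\ \sim\ }\ \bigl|K'(W/G^{\bullet+2})\bigr|.
\]
\end{thmx}

For $W=X\times Y$, the second equivalence is an algebraic form of Hodgkin's K\"unneth theorem \cite{Ho}. For $W=X\times G$ it recovers $K'(X)$ from equivariant $K$-theory. If in addition $G$ is split, it gives Merkurjev's spectral sequence \cite{Me98}
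\[
\mathrm{Tor}_p^{R(G)}(K'_q(X/G),\ZZ)\Longrightarrow K'_{p+q}(X).
\]
For non-split basic groups, Merkurjev proved surjectivity results for the map from equivariant to ordinary $K$-theory \cite{Me98,Me05}. An Eilenberg--Moore formula for quasi-trivial tori is a main step in \cite{BCJR}.

We follow the plan of \cite{BCJR}: first compute on the classifying stack, then propagate the computation by an Eilenberg--Moore formula.

The computation on $BG$ is the case of the first equivalence in which one factor of $G\times G$ acts trivially (Proposition \ref{prop:trivial}). It expresses that $K(BG)$ behaves like a polynomial algebra on the Tits algebras of the fundamental weights. This is true only up to lower terms, and $\Gamma$ permutes the variables. We handle the lower terms by a highest weight filtration. We handle the permutations by passing to geometric fixed points, where only one variable per orbit remains.

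The Eilenberg--Moore formula (Proposition \ref{prop:EM}) is proved by building the $G\times G$-variety $G$ out of varieties on which the first factor acts trivially. This combines the decomposition of the diagonal of the flag variety by Steinberg's basis, as used by Panin \cite{Pa94} and Merkurjev \cite{Me98}, with the stratification of affine space used in \cite{MP,BCJR}.

\subsection*{Outline}

Section \ref{sec:prelim} collects background on equivariant $K$-theory, Tits algebras and coefficient systems. Section \ref{sec:assembly} constructs the first map of Theorem \ref{C} and carries out the computation on $BG$. Section \ref{sec:EM} proves the Eilenberg--Moore formula and Theorem \ref{C}. Section \ref{sec:mirror} deduces Theorems \ref{A} and \ref{B} and the applications.

\subsection*{Conventions}
\begin{enumerate}
\item The field $F$ has arbitrary characteristic, and $F_s\supseteq E$ is a separable closure.
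\item Except in Corollary \ref{cor:base}, schemes are separated and of finite type over $F$.
\item Colimits, Kan extensions and coends of spaces and spectra are taken in the $\infty$-categorical sense. We write $\Sp$ for the $\infty$-category of spectra.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Equivariant $K$-theory}

Let $H$ be a smooth affine group acting on a scheme $X$. We write $K'(X/H)$ for the $K$-theory of the abelian category of $H$-equivariant coherent sheaves. If $X$ is smooth, then $K'(X)=K(X)$, and we omit the prime in the equivariant case as well. Besides Quillen's additivity and d\'evissage theorems \cite{Qu}, we use the following.

\begin{thm}[{Thomason \cite[Theorems 2.7 and 4.1]{Th}}]\label{thm:Th}
For an invariant closed subscheme $X'\subseteq X$, there is a cofiber sequence
\[
K'(X'/H)\to K'(X/H)\to K'((X\setminus X')/H).
\]
If $Y\to X$ is an equivariant torsor under an equivariant vector bundle, then pullback $K'(X/H)\to K'(Y/H)$ is an equivalence.
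\end{thm}

An equivariant structure for a product of groups is a tuple of commuting equivariant structures. Restriction along the diagonal $H\to H\times H$ replaces a pair $(\sigma_1,\sigma_2)$ by its product $\sigma_1\sigma_2$.

Suppose that a finite-dimensional $F$-algebra $A$ acts on an equivariant sheaf $(M,\sigma)$ and commutes with $\sigma$. Then any homomorphism $\rho\colon H\to\GL_1(A)$ gives a new equivariant structure $\sigma\rho$ on $M$. It commutes with the centralizer of $\rho$ in $A$.

\subsection{Reductive groups and Tits algebras}

Let $G$ be reductive, $\Gsc$ the simply connected cover of its derived group, and $\cB$ its variety of Borel subgroups. Let $\mathbf B\subseteq G\times\cB$ be the tautological Borel subgroup scheme and $\mathbf U$ its unipotent radical. Then $\mathbf B/\mathbf U=T\times\cB$ for a torus $T$ over $F$ with character lattice $\Lambda$. The group $\mathbf U$ has a canonical filtration by normal subgroups whose successive quotients are $G$-equivariant vector bundles \cite[XXVI, 2.1]{SGA3}. Over $F_s$, each $\lambda\in\Lambda$ gives an equivariant line bundle $\cL_\lambda$ on $\cB$.

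For $i\in\Delta$ let $\omega_i$ be the fundamental weight of $\Gsc$, and put $V_i=H^0(\cB_{F_s},\cL_{\omega_i})$. We normalize signs so that $V_i$ has highest weight $\omega_i$. This weight has multiplicity one, and the equivariant endomorphisms of $V_i$ are scalars \cite[II.2]{Ja}.

If $G=\Gsc\times R$ is basic, we also choose a $\Gamma$-stable basis $(\omega_i)_{i\in I}$ of the character lattice of $R$. For $i\in I$ we let $V_i$ be the corresponding one-dimensional representation. We put $N=\Delta\sqcup I$, so that $\Lambda=\ZZ^N$. For a set of indices $S$, write
\[
\omega_S=\sum_{i\in S}\omega_i,\qquad V_S=\bigotimes_{i\in S}V_i.
\]

For $\gamma\in\Gal(F_s/F)$, the $\gamma$-conjugate of $V_i$ is isomorphic to $V_{\gamma i}$, uniquely up to a scalar. We obtain canonical semilinear isomorphisms $\End(V_i)\to\End(V_{\gamma i})$, compatible with the group actions. By uniqueness they form a descent datum, as in \cite{Ti}.

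Let $\Orb$ be the category of transitive $\Gamma$-sets. For $O\in\Orb$, an \emph{$O$-family} of subsets of a $\Gamma$-set is an assignment $o\mapsto S_o$ with $S_{\gamma o}=\gamma S_o$. For an $O$-family $S$ of subsets of $\Delta$, or of $N$ in the basic case, put
\[
A(O,S)=\Bigl(\prod_{o\in O}\End(V_{S_o})\Bigr)^{\Gal(F_s/F)}.
\]
For $O=\Gamma/\Gal(E/L)$, such a family is the same as a $\Gal(E/L)$-stable subset, and $A(O,S)$ is the algebra $A_{S,L}$ of the introduction. A sheaf $M$ with an action of $A(O,S)$ decomposes over $F_s$ as $\bigoplus_{o\in O}M_o$.

If $G$ is basic and $P\subseteq S$ is a subfamily, the action of $G$ on the tensor factors indexed by $P$ descends to a homomorphism
\[
\rho_P\colon G\to\GL_1(A(O,S)).
\]
For disjoint subfamilies $P$ and $Q$ these homomorphisms commute, and $\rho_P\rho_Q=\rho_{P\sqcup Q}$.

\begin{defn}\label{def:P}
The objects of $\cP$ are the pairs $(O,S)$ with $S$ an $O$-family of subsets of $\Delta$. A morphism $(O,S)\to(O',S')$ is a map $f\colon O\to O'$ in $\Orb$ with $S_o\supseteq S'_{f(o)}$ for all $o$.
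\end{defn}

Such a morphism induces an algebra map $A(O',S')\to A(O,S)$. Restriction of scalars makes $K(A(O,S))$ a covariant functor on $\cP$.

We need one fact about split flag varieties.

\begin{thm}[{\cite{St}, \cite[1.6]{KL}; see \cite{Me98,Me05} for arbitrary fields}]\label{thm:St}
Let $G$ be split, semisimple and simply connected. Then $K_0(\cB/G)=\ZZ[\Lambda]$ is a free $R(G)$-module on the line bundles of weights
\[
\lambda_w=w^{-1}\sum_{i\,:\,w^{-1}\alpha_i<0}\omega_i,
\]
where $w$ runs over the Weyl group. Moreover, the external product
\[
\ZZ[\Lambda]\otimes_{R(G)}\ZZ[\Lambda]\to K_0((\cB\times\cB)/G)
\]
is an isomorphism.
\end{thm}

\subsection{Coefficient systems}

A \emph{coefficient system} is a covariant functor $\cE\colon\Orb\to\Sp$. Its \emph{geometric fixed points} are
\[
\Phi\cE=\cofib\bigl(\colim_{O\neq *}\cE(O)\to\cE(*)\bigr).
\]
A map of coefficient systems which is an equivalence on all $O\ne *$ and on $\Phi$ is an equivalence on $*$.

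\begin{lem}\label{lem:induced}
Let $Y$ be a $\Gamma$-set, and let $\cE$ be the left Kan extension of a functor $\cE'\colon\Orb_{/Y}\to\Sp$ to $\Orb$. Then
\[
\cE(O)\simeq\bigoplus_{O'\subseteq O\times Y}\cE'(O'),\qquad
\Phi\cE\simeq\bigoplus_{y\in Y^\Gamma}\Phi\bigl(\cE'|_{\Orb_{/\{y\}}}\bigr),
\]
where $O'$ runs over the orbits in $O\times Y$.
\end{lem}

\begin{proof}
The comma category computing $\cE(O)$ is $\Orb_{/O\times Y}$. It is a disjoint union of categories with terminal objects $O'$, which gives the first formula. For the second, $\Phi\cE$ is the cofiber of the map from the colimit of $\cE'$ over the objects $O\to Y$ with $O\neq *$ to its colimit over all of $\Orb_{/Y}$. The two index categories agree over every orbit of $Y$ that is not a point.
\end{proof}

We apply this when $\cE(O)$ is the $K$-theory of a category of sheaves $M$ whose components $M_o$ carry Galois-compatible gradings by $Y$. Then $\cE'(y\colon O\to Y)$ is the $K$-theory of the objects with $M_o$ concentrated in degree $y(o)$. Every object decomposes according to the orbits in $O\times Y$. By the first formula, the natural map from the Kan extension of $\cE'$ to $\cE$ is therefore an equivalence.

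A genuine $\Gamma$-spectrum $\underline{\cE}$ gives a coefficient system $\cE(\Gamma/H)=\underline{\cE}^H$, functorial by transfers. For a pointed $\Gamma$-space $X$ we have
\begin{equation}\label{eq:bredon}
(X\otimes\underline{\cE})^\Gamma\simeq\int^{\Gamma/H\in\Orb}\Sigma^\infty X^H\otimes\cE(\Gamma/H),
\end{equation}
because both sides preserve colimits in $X$ and agree on orbits. The semilinear action of $\Gamma_S$ on $A_{S,E}$ defines a genuine $\Gamma_S$-spectrum $\underline K(A_S)$ \cite{BGS}. Its $H$-fixed points are $K(A_{S,E^H})$, and its transfers are given by restriction of scalars.

\section{The assembly map for equivariant $K$-theory}\label{sec:assembly}

Throughout this section and the next, $G=\Gsc\times R$ is basic.

\subsection{The category of cubes}

Let $\square$ be the category whose objects are the subsets of $N$, a morphism $S\to S'$ being a decomposition $S=S'\sqcup P\sqcup Q$. Morphisms compose by taking the union of the sets $P$ and of the sets $Q$. This is the $N$-fold power of $\bullet\rightrightarrows\bullet$. We think of $S$ as the cube $[0,1]^S$. A morphism picks the face on which the coordinates in $P$ are $1$ and those in $Q$ are $0$.

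\begin{defn}\label{def:J}
The objects of $\cJ$ are the pairs $(O,S)$ with $S$ an $O$-family of subsets of $N$. A morphism $(O,S)\to(O',S')$ is a triple $(f,P,Q)$, where $f\colon O\to O'$ is a map in $\Orb$ and $P,Q$ are $O$-families with
\[
S_o=S'_{f(o)}\sqcup P_o\sqcup Q_o\quad\text{for all } o\in O.
\]
We write $p\colon\cJ\to\Orb$ for the projection.
\end{defn}

The fiber of $p$ over $*$ is $\square^\Gamma$, the power of $\bullet\rightrightarrows\bullet$ indexed by $N/\Gamma$. The comma category of $p$ over $\Gamma/H$ is the category $\cJ$ formed with $H$ in place of $\Gamma$.

\begin{lem}\label{lem:Phi}
For $\cK\colon\cJ\to\Sp$, the left Kan extension $p_!\cK$ satisfies
\[
\Phi\,p_!\cK\simeq\colim_{S\in\square^\Gamma}\Phi\,\cK(-,S),
\]
naturally in $\cK$.
\end{lem}

\begin{proof}
Let $j\colon\cJ'\to\cJ$ be the inclusion of the objects with $O\neq *$. No object of $\square^\Gamma$ maps to an object of $\cJ'$. The left side is the colimit over $\cJ$ of $\overline\cK=\cofib(j_!j^*\cK\to\cK)$. This functor vanishes on $\cJ'$, so it is left Kan extended from $\square^\Gamma$.

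It remains to compute $\overline\cK(*,S)$. The functor sending $O\ne*$ to $(O,S)\to(*,S)$ is right adjoint to the projection from $\cJ'_{/(*,S)}$. It is therefore cofinal, and $\overline\cK(*,S)\simeq\Phi\,\cK(-,S)$.
\end{proof}

\subsection{Constructing the assembly map}

Let $W$ be a $G\times G$-scheme. In this section we also allow an auxiliary smooth affine group to act on $W$, commuting with $G\times G$. All sheaves are then equivariant for this group as well, and we leave it out of the notation.

\begin{construction}\label{con:assembly}
For $(O,S)\in\cJ$, let $\cC_W(O,S)$ be the category of $G\times G$-equivariant coherent sheaves $(M,\sigma_1,\sigma_2)$ on $W$ with a commuting action of $A(O,S)$. A morphism $(f,P,Q)\colon(O,S)\to(O',S')$ acts by
\[
(M,\sigma_1,\sigma_2)\longmapsto(M,\sigma_1\rho_P,\sigma_2\rho_Q),
\]
followed by restriction of scalars to $A(O',S')$. This is well defined because $\rho_P$, $\rho_Q$ and $A(O',S')$ commute with each other. We obtain a strict functor from $\cJ$ to abelian categories and exact functors.

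The functors $(M,\sigma_1,\sigma_2)\mapsto(M,\sigma_1\sigma_2\rho_S)$ take values in sheaves equivariant for the diagonal action. They form a strict cocone, since $\rho_P\rho_Q\rho_{S'}=\rho_S$. The induced map
\[
\alpha_W\colon\colim_{\cJ}K\cC_W\longrightarrow K'(W/G)
\]
is the \emph{assembly map}.
\end{construction}

\subsection{The computation on the classifying stack}

\begin{prop}\label{prop:trivial}
If the first factor of $G\times G$ acts trivially on $W$, then $\alpha_W$ is an equivalence.
\end{prop}

\begin{proof}
Write $\cC=\cC_W$.

\emph{Step 1: geometric fixed points.}
Let $\cK_\infty(O)=K'(W/G;A(O,\emptyset))$. The algebra $A(O,\emptyset)$ is the center of $A(O,S)$, so the cocone lifts to a map of coefficient systems $p_!K\cC\to\cK_\infty$. Its value at $\Gamma/H$ is the assembly map over the field $E^H$. By induction on $|\Gamma|$, we may assume that this is an equivalence for $H\ne\Gamma$. By Lemma \ref{lem:Phi}, it remains to show that
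\begin{equation}\label{eq:Phi}
\colim_{S\in\square^\Gamma}\Phi\,K\cC(-,S)\longrightarrow\Phi\,\cK_\infty
\end{equation}
is an equivalence.

\emph{Step 2: the highest weight filtration.}
By hypothesis, $\sigma_1$ makes each $M_o$ a sheaf of $\Gsc$-modules. Let $L(\lambda)$ be the simple $\Gsc$-module of highest weight $\lambda$. The socle filtration of $M_o$ consists of coherent subsheaves, and it is finite because $W$ is noetherian. Being canonical, it is preserved by all the other structure and by the Galois action. Thus every object of $\cC(O,S)$ has a finite filtration whose quotients are \emph{semisimple}, by which we mean that their components are semisimple $\Gsc$-modules.

Define the height of a weight by $h(\nu)=\sum_{\alpha>0}\langle\nu,\alpha^\vee\rangle$. It is $\Gamma$-invariant, and only finitely many dominant weights of $\Gsc$ have a given height. List the $\Gamma$-orbits of dominant weights as $Y_0=\{0\},Y_1,Y_2,\dots$, in order of nondecreasing height. Let $\cC_m(O,S)\subseteq\cC(O,S)$ consist of those $M$ for which
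\[
\lambda+\omega_{S_o\cap\Delta}\in Y_0\cup\dots\cup Y_m
\]
whenever $L(\lambda)$ is a composition factor of $M_o$.

Consider a morphism $(f,P,Q)$. By Morita theory we can write $M_o=V_{P_o}\otimes M'$, with $\sigma_1$ acting on $M'$. The new structure $\sigma_1\rho_P$ acts on both factors. Each of its composition factors $L(\mu)$ therefore satisfies $\mu\le\lambda+\omega_{P_o\cap\Delta}$ for some composition factor $L(\lambda)$ of $M_o$. Hence
\[
\mu+\omega_{S'_{f(o)}\cap\Delta}\ \le\ \lambda+\omega_{S_o\cap\Delta}-\omega_{Q_o\cap\Delta}.
\]
The left side either equals $\lambda+\omega_{S_o\cap\Delta}$ or has smaller height. So the $\cC_m$ are subfunctors exhausting $\cC$. Moreover, if $Q$ meets $\Delta$, the morphism carries $\cC_m$ into $\cC_{m-1}$.

\emph{Step 3: the higher graded pieces do not contribute.}
Let $m>0$ and $\gr_m=\cofib(K\cC_{m-1}\to K\cC_m)$. We claim that
\begin{equation}\label{eq:gr}
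\colim_{S\in\square^\Gamma}\Phi\,\gr_m(-,S)=0.
\end{equation}
For $S\in\square^\Gamma$, let $\cD_m(O,S)$ be the category of semisimple objects all of whose factors $L(\lambda)$ satisfy $\lambda+\omega_{S\cap\Delta}\in Y_m$. By d\'evissage, $\gr_m(O,S)\simeq K\cD_m(O,S)$, naturally in $O$. The isotypic decomposition grades the objects of $\cD_m(O,S)$ by $Y_m$. If $Y_m$ is not a point, \eqref{eq:gr} follows from Lemma \ref{lem:induced}.

Suppose that $Y_m=\{\nu\}$. Since $\nu\neq0$, there is a $\Gamma$-orbit $J\subseteq\Delta$ on which the coordinates of $\nu$ are positive. Let $S=S'\sqcup J$ be $\Gamma$-stable. Let $t,u\colon S\to S'$ be the morphisms with $P=J$ and with $Q=J$, respectively. By Step 2, $u$ induces the zero map of coefficient systems $\gr_m(-,S)\to\gr_m(-,S')$. We show that $t$ induces an equivalence.

Put $\lambda=\nu-\omega_{S\cap\Delta}$ and $\lambda'=\lambda+\omega_J$. By the choice of $J$, one of these weights is dominant if and only if the other is. If neither is dominant, both coefficient systems vanish. Otherwise, an object $M$ of $\cD_m(O,S)$ has components
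\[
M_o=V_J\otimes L(\lambda)\otimes M_o'.
\]
Here $\End(V_J)$ acts on the first factor, $\sigma_1|_{\Gsc}$ acts on the second, and all the remaining structure lives on $M_o'$. In $t(M)$, the group $\Gsc$ acts diagonally on $V_J\otimes L(\lambda)$.

Let $U\subseteq V_J\otimes L(\lambda)$ be the submodule generated by the line of highest weight $\lambda'$, and let $U'$ be its radical. Then $U/U'=L(\lambda')$. The subsheaves
\[
U'\otimes M_o'\ \subseteq\ U\otimes M_o'\ \subseteq\ t(M)_o
\]
have intrinsic descriptions. The larger is the $\Gsc$-submodule generated by the weight space of $\lambda'$, for any Borel subgroup and maximal torus in it, and the smaller is its radical. They therefore descend to $F$ and define a filtration of $t|_{\cD_m(O,S)}$ by exact functors with exact quotients.

The top and bottom quotients take values in $\cC_{m-1}(O,S')$. The middle quotient is a functor $\cD_m(O,S)\to\cD_m(O,S')$, given over $F_s$ by
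\[
V_J\otimes L(\lambda)\otimes M_o'\longmapsto L(\lambda')\otimes M_o'.
\]
It is an equivalence over $F_s$, and hence over $F$ by Galois descent. By additivity, $t$ induces an equivalence on $\gr_m$.

Now compute \eqref{eq:gr} by first taking the coequalizer in the direction $J$. This is the cofiber of $t-u$, which vanishes for every $S'$. The claim follows.

\emph{Step 4: the bottom piece.}
By Step 3, we may replace $\cC$ by $\cC_0$ in \eqref{eq:Phi}. The category $\cC_0(O,S)$ is zero unless $S\subseteq I$. In that case all composition factors are trivial, so the perfect group $\Gsc$ acts trivially through $\sigma_1$. Thus $\sigma_1$ amounts to a grading by $\ZZ^I$, and Lemma \ref{lem:induced} gives
\[
\Phi\,K\cC_0(-,S)\simeq\bigoplus_{\chi\in(\ZZ^I)^\Gamma}D(\chi,S),
\]
where $D(\chi,S)$ is the contribution of the objects of degree $\chi$.

A morphism $S=S'\sqcup P\sqcup Q$ carries objects of degree $\chi$ to objects of degree $\chi+\omega_P$. The source of \eqref{eq:Phi} is therefore the colimit of the $D(\chi,S)$ over the poset of cubes in the standard cubulation of $\RR^{I/\Gamma}$. On objects of degree $\chi$, the cocone twists $\sigma_2$ by a character. So it maps each $D(\chi,S)$ to $\Phi\,\cK_\infty$ by an equivalence. The poset of cubes is contractible, hence \eqref{eq:Phi} is an equivalence.
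\end{proof}

\section{Eilenberg--Moore formulas}\label{sec:EM}

We fix an arbitrary $G\times G$-scheme $W$. We first state the Eilenberg--Moore formula and deduce Theorem \ref{C} from it. Its proof occupies the rest of the section.

\subsection{Gluing the assembly map}

\begin{construction}
Let $Y$ be a $G\times G$-scheme. For $k\ge-1$, let $G^{k+2}\times G$ act on $W\times Y$ by
\[
(g_0,\dots,g_{k+1};g)\cdot(w,y)=\bigl((g_0,g)w,\ (g_{k+1},g)y\bigr).
\]
Let $\mathrm{Bar}_k(Y)$ be the category of equivariant coherent sheaves, and write $(\sigma_0,\dots,\sigma_{k+1};\tau)$ for the equivariant structure. These categories form an augmented simplicial object. For $0\le j\le k$, the $j$-th face multiplies $\sigma_j$ and $\sigma_{j+1}$, and the $j$-th degeneracy inserts the trivial structure between them. We put
\[
\Psi(Y)=\cofib\bigl(|K\mathrm{Bar}_\bullet(Y)|\to K\mathrm{Bar}_{-1}(Y)\bigr).
\]
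\end{construction}

\begin{lem}\label{lem:split}
If the first factor of $G\times G$ acts trivially on $Y$, then $\Psi(Y)=0$. The same holds if all sheaves carry a commuting action of a fixed finite-dimensional algebra.
\end{lem}

\begin{proof}
Appending the trivial structure after $\sigma_{k+1}$ is an extra degeneracy.
\end{proof}

Let $G\times G$ act on $G$ by $(g_1,g_2)g=g_1gg_2^{-1}$. Restriction to $W\times\{1\}$ identifies $K\mathrm{Bar}_k(G)$ with $K'(W/G^{k+2})$ for all $k\ge-1$. The restricted structure is $(\sigma_0,\dots,\sigma_k,\sigma_{k+1}\tau)$.

\begin{prop}[Eilenberg--Moore]\label{prop:EM}
We have $\Psi(G)=0$. That is, the map
\[
|K'(W/G^{\bullet+2})|\to K'(W/G)
\]
is an equivalence.
\end{prop}

This is the second equivalence of Theorem \ref{C}. The first follows from it.

\begin{thm}\label{thm:main}
The assembly map $\alpha_W$ is an equivalence for every $G\times G$-scheme $W$.
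\end{thm}

\begin{proof}
Let $\cC^k(O,S)$ be the category of objects of $\mathrm{Bar}_k(\mathrm{pt})$ with a commuting action of $A(O,S)$. Apply Construction \ref{con:assembly} to the pair of structures $(\sigma_{k+1},\tau)$. Its transition functors and its cocone commute with faces and degeneracies. We obtain a map of augmented simplicial spectra
\[
\colim_\cJ K\cC^\bullet\longrightarrow K'(W/G^{\bullet+2}),
\]
which is $\alpha_W$ in degree $-1$. The source is a colimit diagram by Lemma \ref{lem:split}, and the target is a colimit diagram by Proposition \ref{prop:EM}.

In degree $k\ge0$, the structure $\sigma_{k+1}$ covers the trivial action on $W$. The map is then an equivalence by Proposition \ref{prop:trivial}, with auxiliary group $G^{k+1}$. Hence it is an equivalence in degree $-1$.
\end{proof}

For a $G$-scheme $X$, let $\cC^1_X(O,S)$ be the category of $G$-equivariant coherent sheaves on $X$ with a commuting action of $A(O,S)$. Let $(f,P,Q)$ act by $(M,\sigma)\mapsto(M,\sigma\rho_P)$ and restriction of scalars.

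\begin{cor}\label{cor:compare}
For every $G$-scheme $X$, the forgetful functors induce an equivalence
\[
\colim_\cJ K\cC^1_X\xrightarrow{\ \sim\ }K'(X).
\]
\end{cor}

\begin{proof}
Take $W=X\times G$, where the first factor of $G\times G$ acts on $X$ and the second acts on $G$ by left translation. Restriction to $X\times\{1\}$ identifies $\alpha_W$ with the stated map.
\end{proof}

\subsection{The flag variety}

The construction $\Psi$ has three formal properties.
\begin{enumerate}
\item[(a)] An invariant closed subscheme $Y'\subseteq Y$ gives a cofiber sequence $\Psi(Y')\to\Psi(Y)\to\Psi(Y\setminus Y')$.
\item[(b)] If $Y'\to Y$ is an equivariant torsor under an equivariant vector bundle, then $\Psi(Y)\simeq\Psi(Y')$.
\item[(c)] Let $Y_1,Y_2$ be smooth projective $G\times G$-schemes. A class in $K_0((Y_1\times Y_2)/G^2)$ induces a homotopy class of maps $\Psi(Y_1\times Y)\to\Psi(Y_2\times Y)$. This assignment is additive, sends the diagonal to the identity, and sends convolution to composition.
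\end{enumerate}
Properties (a) and (b) follow from Theorem \ref{thm:Th} in each simplicial degree.

For (c), compute $K'$ using bounded derived categories with coherent cohomology. The last two coordinates of $G^{k+2}\times G$ make the stacks $[(W\times Y)/(G^{k+2}\times G)]$ a diagram over $B(G^2)$, with flat transition maps. The diagram for $Y_i\times Y$ is its base change along $[Y_i/G^2]\to B(G^2)$. By flat base change, the integral transform with an equivariant perfect kernel is a map of augmented simplicial stable categories. It depends exactly on the kernel, so additivity applies. The statement on convolution follows from base change and the projection formula.

\begin{lem}\label{lem:inj}
The base change map from $K_0((\cB\times\cB)/\Gsc)$ to the same group over $F_s$ is injective.
\end{lem}

\begin{proof}
Let $Z_d\subseteq\cB\times\cB$ be the closed subvariety of pairs whose relative position has length at most $d$. It is defined over $F$. Over $F_s$, the stratum $Z_d\setminus Z_{d-1}$ is a disjoint union of orbits. Equivariant coherent sheaves on it are thus vector bundles. They form a category of finite length, whose $K_0$ is free abelian. The kernel of base change is torsion by a transfer argument, so base change is injective on each stratum.

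Over $F_s$, each orbit is an iterated affine bundle over $\cB$. Its equivariant $K$-theory is pulled back from $\cB$, and so extends to its closure. Hence the boundary maps in the localization sequences vanish, and $K'_0(Z_{d-1}/\Gsc)\to K'_0(Z_d/\Gsc)$ is injective over $F_s$. A diagram chase now proves by induction on $d$ that base change is injective on $K_0'(Z_d/\Gsc)$.
\end{proof}

Let $G\times G$ act on $G\times\cB$ by $(g_1,g_2)(g,b)=(g_1gg_2^{-1},g_2b)$, and on $\cB\times\cB$ factorwise. The equivariant map
\[
G\times\cB\to\cB\times\cB,\qquad(g,b)\mapsto(gb,b),
\]
is a torsor under $\mathbf B$, acting by right multiplication. Dividing by $\mathbf U$ gives an equivariant $T$-torsor
\begin{equation}\label{eq:torsor}
\cT=(G\times\cB)/\mathbf U\longrightarrow\cB\times\cB.
\end{equation}
Over $F_s$, its associated line bundles are the $\cL_\lambda\boxtimes\cL_{-\lambda}$.

\begin{prop}\label{prop:flag}
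Let $G\times G$ act on $\cB$ through the first factor and on $Y$ through the second. Then $\Psi(\cB\times Y)=0$.
\end{prop}

\begin{proof}
We show that the class $\delta\in K_0((\cB\times\cB)/\Gsc)$ of the diagonal is an integral combination of convolutions through smooth projective schemes with trivial action. By (c) and Lemma \ref{lem:split}, the identity of $\Psi(\cB\times Y)$ is then null. For this purpose we may assume $G=\Gsc$.

By Theorem \ref{thm:St}, over $F_s$ we have $\delta=\sum_w[\cL_{\lambda_w}]\boxtimes f_w$ for unique $f_w\in\ZZ[\Lambda]$. The group $\Gamma$ acts by automorphisms of the based root datum, so it permutes the $\lambda_w$. It fixes $\delta$, so by uniqueness the element
\[
\sum_w[\cL_{\lambda_w}]\otimes f_w\in\ZZ[\Lambda\times\Lambda]
\]
is $\Gamma$-invariant. The equivariant $K_0$ is graded by the characters of the center of $G$, and $\delta$ has degree zero. By uniqueness again, only pairs $(\lambda,\mu)$ with $\lambda+\mu$ in the root lattice occur. So, over $F_s$, the class $\delta$ is an integral combination of the sums of $[\cL_\lambda\boxtimes\cL_\mu]$ over $\Gamma$-orbits of such pairs. By Lemma \ref{lem:inj}, it suffices to realize each orbit sum by a convolution defined over $F$.

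Let $L$ be the fixed field of the stabilizer of $(\lambda,\mu)$. By \eqref{eq:torsor}, the $G\times G$-equivariant line bundle
\[
a=\cL_\lambda\boxtimes\cL_{-\lambda}
\]
descends to $L$. The equivariant line bundle $\cL_{\lambda+\mu}$ on $\cB$ descends as well. Indeed, up to sign the line bundles of the simple roots are the isotypic summands of the first graded piece of $\mathbf U$. The Galois group permutes these summands, which gives a descent datum on every invariant monomial in them. Hence
\[
b=a\otimes(\cO\boxtimes\cL_{\lambda+\mu})=\cL_\lambda\boxtimes\cL_\mu
\]
also descends to $L$.

Let $Y'$ be $\cB_L$, viewed as an $F$-scheme with trivial action. Regard $a$ as an equivariant kernel on $\cB\times Y'$ and $b$ as one on $Y'\times\cB$. In their convolution, the two line bundles on the middle factor cancel. Since $R\Gamma(\cB,\cO)=F$, the convolution becomes the required orbit sum over $F_s$.
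\end{proof}

\subsection{Eilenberg--Moore for basic groups}

The next argument is the stratification of \cite{MP} and \cite{BCJR}, applied to the torsor \eqref{eq:torsor}.

\begin{lem}\label{lem:T}
We have $\Psi(\cT)=0$.
\end{lem}

\begin{proof}
Let $F\subseteq L\subseteq E$, and let $J\subseteq N$ be stable under $\Gal(E/L)$. Let $T_{J,L}$ be the quotient of $T_L$ with character lattice $\ZZ^J$. Let $\cT_{J,L}\to(\cB\times\cB)_L$ be the torsor under $T_{J,L}$ induced by $\cT$. We show that $\Psi(\cT_{J,L})=0$ by induction on $|J|$. The lemma is the case $(J,L)=(N,F)$.

For $J=\emptyset$, apply Proposition \ref{prop:flag} to $Y=\cB_L$. In general, $T_{J,L}$ is the group of units of an \'etale $L$-algebra, on which it acts linearly. Let $\mathcal V\to(\cB\times\cB)_L$ be the associated equivariant vector bundle. By (b) and the case $J=\emptyset$, we have $\Psi(\mathcal V)=0$.

Over $F_s$, the fibers of $\mathcal V$ are $\mathbb A^J$. The stratification by the number of nonzero coordinates is invariant and defined over $L$. Its open stratum is $\cT_{J,L}$. Every other stratum is a disjoint union of schemes $\cT_{J',L'}$, where $J'\subsetneq J$ and $L'$ is the fixed field of the stabilizer of $J'$ in $\Gal(E/L)$. The claim follows from (a) and the inductive hypothesis.
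\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:EM}]
The filtration of $\mathbf U$ factors $G\times\cB\to\cT$ into equivariant torsors under equivariant vector bundles. So $\Psi(G\times\cB)=0$ by (b) and Lemma \ref{lem:T}. The structure sheaf of $\cB$ gives kernels from the point to $\cB$ and back, whose convolution is $R\Gamma(\cB,\cO)=F$. By (c), $\Psi(G)$ is a retract of $\Psi(G\times\cB)$.
\end{proof}

\section{$K$-theory of reductive groups via the topological mirror}\label{sec:mirror}

From now on $G$ is any reductive group.

\subsection{Deducing the mirror description}

\begin{construction}\label{con:res}
Let $C$ be the radical of $G$, and let $R$ be the Weil restriction of the split torus $C_E$ to $F$. The norm map $R\to C$ is surjective. We obtain a central extension
\[
1\to Z\to\widetilde G\to G\to1,\qquad\widetilde G=\Gsc\times R,
\]
with $\widetilde G$ basic. We use the notation $N=\Delta\sqcup I$ and $\cJ$ for $\widetilde G$.

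The lattice $\Lambda$ embeds in $\ZZ^N$, and $Z$ is the group of multiplicative type with character group $Z^*=\ZZ^N/\Lambda$. Since $\Gsc\times C\to G$ is an isogeny, $\Lambda_\RR=\RR^\Delta\oplus U$ for a $\Gamma$-stable subspace $U\subseteq\RR^I$.
\end{construction}

For $(O,S)\in\cP$, let $\fT(O,S)$ be the space of equivariant maps $x\colon O\to\fT$ with $x(o)\in\fT_{S_o}$ for all $o$. This is a contravariant functor on $\cP$, and $\fT(\Gamma/H,S)=\fT_S^H$. Theorem \ref{A} is the case $Y=\mathrm{pt}$ of the following.

\begin{thm}\label{thm:mirror}
For every scheme $Y$, there is an equivalence
\[
\int^{(O,S)\in\cP}\Sigma^\infty_+\fT(O,S)\otimes K'(Y;A(O,S))\ \simeq\ K'(G\times Y).
\]
\end{thm}

\begin{proof}
Apply Corollary \ref{cor:compare} to the action of $\widetilde G$ on $X=G\times Y$ by left translation. Restriction to $\{1\}\times Y$ identifies $\cC^1_X(O,S)$ with the category of coherent sheaves on $Y$ with commuting actions of $Z$ and $A(O,S)$. An action of $Z$ is a Galois-compatible grading of the components $M_o$ by $Z^*$. Since $Z$ acts on $V_i$ through $\omega_i$, twisting by $\rho_P$ shifts the grading of $M_o$ by $\omega_{P_o}$.

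Let $\widehat\cJ$ be the category of triples $(O,S,\chi)$, where $(O,S)\in\cJ$ and $\chi\colon O\to Z^*$ is equivariant. Its morphisms are the morphisms $(f,P,Q)$ of $\cJ$ with $\chi'(f(o))=\chi(o)+\omega_{P_o}$. The comma category of $\widehat\cJ\to\cJ$ over $(O,S)$ is a disjoint union of categories with terminal objects, one for each orbit in $O\times Z^*$. As in Lemma \ref{lem:induced}, it follows that $K\cC^1_X$ is the left Kan extension of $(O,S,\chi)\mapsto K'(Y;A(O,S))$. Therefore
\begin{equation}\label{eq:hat}
K'(G\times Y)\simeq\colim_{(O,S,\chi)\in\widehat\cJ}K'(Y;A(O,S)),
\end{equation}
where all transition maps are restrictions of scalars.

The diagram in \eqref{eq:hat} factors through the functor
\[
\pi\colon\widehat\cJ\to\cP,\qquad(O,S,\chi)\mapsto(O,S\cap\Delta).
\]
Its colimit is thus the coend of $K'(Y;A(-))$ with the presheaf $x\mapsto|x/\pi|$ of classifying spaces of comma categories. We must identify this presheaf with $\fT(-)$.

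Consider the poset of cubes in the standard cubulation of $\RR^N$, with arrows from a cube to its faces. Let $\widehat\square$ be its quotient by the free action of $\Lambda$. Its objects are the cubes $\chi+[0,1]^S$ with $\chi\in Z^*$. Its classifying space is $\RR^N/\Lambda$, compatibly with $\Gamma$. The fiber of $\widehat\cJ$ over $O$ is the category of equivariant functors $O\to\widehat\square$.

For $x=(O,S)\in\cP$, let $\widehat\square(x)$ be the full subcategory of this fiber in which the cube at $o$ has all its directions in $S_o\sqcup I$. An object of $x/\pi$ consists of a family of cubes over some $O'$ and a map $O\to O'$. Pulling the family back to $O$ defines a functor $x/\pi\to\widehat\square(x)$, natural in $x$. It is right adjoint to the inclusion, so it induces a homotopy equivalence.

Geometric realization commutes with fixed points of finite groups. Hence $|\widehat\square(x)|$ is the space of equivariant maps $O\to\RR^N/\Lambda$ whose value at $o$ has integral $i$-th coordinate for all $i\in\Delta\setminus S_o$.

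Finally, choose a $\Gamma$-stable complement $U'$ to $U$ in $\RR^I$. Then $\RR^N/\Lambda=\fT\times U'$. For $i\in\Delta$, the $i$-th coordinate vanishes on $U'$ and is given on $\fT$ by $\alpha_i^\vee$. Contracting $U'$ gives a natural equivalence $|\widehat\square(x)|\simeq\fT(x)$.
\end{proof}

Write $\partial\fT_S=\bigcup_{S'\subsetneq S}\fT_{S'}$. The quotient $\fT_S/\partial\fT_S$ is a finite pointed $\Gamma_S$-CW complex. For $S=\emptyset$ it is $\fT_\emptyset$ with a disjoint base point.

\begin{cor}\label{cor:filtration}
The spectrum $K(G)$ has a filtration $0=F_{-1}\to F_0\to\dots\to F_{|\Delta|}=K(G)$ with
\[
F_k/F_{k-1}\simeq\bigoplus_{[S],\ |S|=k}\bigl((\fT_S/\partial\fT_S)\otimes\underline K(A_S)\bigr)^{\Gamma_S}.
\]
\end{cor}

\begin{proof}
Filter the presheaf $\fT(-)$ by the subspaces of maps with values in $\bigcup_{|J|\le k}\fT_J$. At $(O,S)$, the $k$-th quotient is a wedge indexed by the subfamilies $J\subseteq S$ of size $k$. For $O=\Gamma/H$, the summand indexed by $J$ is $(\fT_J/\partial\fT_J)^H$.

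Let $\cP_k\subseteq\cP$ be the full subcategory of families of size $k$. The category of maps from $(O,S)$ to objects of $\cP_k$ is a disjoint union of categories with initial objects $(O,J)$. So the $k$-th quotient is left Kan extended from $\cP_k^{\mathrm{op}}$, and its coend can be computed over $\cP_k$. This category is the disjoint union of the orbit categories of the groups $\Gamma_S$. Now apply \eqref{eq:bredon}.
\end{proof}

\subsection{Simply connected groups}

\begin{thm}\label{thm:sc}
Let $G$ be semisimple and simply connected, and let $X$ be a $G$-torsor over $F$. Then
\[
K(X)\simeq\bigoplus_{[S]}\bigl(\mathbb S^{\RR S}\otimes\underline K(A_S)\bigr)^{\Gamma_S}.
\]
\end{thm}

\begin{proof}
We first show that $K(X)$ does not depend on $X$. Let $A$ be the separable $F$-algebra obtained by descent from $\prod_{i\in\Delta}\End(V_i)$, with its homomorphism $\rho\colon G\to\GL_1(A)$. By Hilbert's Theorem 90, the $\GL_1(A)$-torsor induced by $X$ is trivial. So there is a morphism $\varphi=(\varphi_i)\colon X\to\GL_1(A)$ with $\varphi(gx)=\rho(g)\varphi(x)$.

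The functor $M\mapsto\cO_X\otimes M$ is an equivalence from finitely generated $A(O,S)$-modules to $\cC^1_X(O,S)$. Multiplication by $\varphi_P=\prod_{i\in P}\varphi_i$ identifies the equivariant structure on $\cO_X\otimes M$ with its twist by $\rho_P$. These identifications are compatible with composition, since $\varphi_{P\sqcup P'}=\varphi_P\varphi_{P'}$. Thus $\cC^1_X$ is equivalent to the diagram of module categories with restriction of scalars. Corollary \ref{cor:compare} gives $K(X)\simeq K(G)$.

It remains to split the filtration of Corollary \ref{cor:filtration}. We have $\fT_S=(\RR/\ZZ)^S$ and $\fT_S/\partial\fT_S=\mathbb S^{\RR S}$. Restricting the coend to the orbit category of $\Gamma_S$ gives a map
\[
\bigl((\fT_S)_+\otimes\underline K(A_S)\bigr)^{\Gamma_S}\to F_{|S|}.
\]
Its projection to the graded piece is the map to the summand $[S]$ induced by the collapse $(\fT_S)_+\to\mathbb S^{\RR S}$. So it suffices to find a section of this collapse in genuine $\Gamma_S$-spectra.

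The map $S^1\wedge(S^1)_+\to S^1\wedge S^1$ has a section up to homotopy. The $S$-fold smash power of this section is a $\Gamma_S$-equivariant homotopy section of
\[
\mathbb S^{\RR S}\wedge(\fT_S)_+\to\mathbb S^{\RR S}\wedge\mathbb S^{\RR S}.
\]
Desuspending by $\mathbb S^{\RR S}$ gives the required section.
\end{proof}

\begin{example}
For $\Gamma=1$, Theorem \ref{thm:sc} is \eqref{eq:inner}. For an outer form, let $E/F$ be separable quadratic and $G=\mathrm{SU}(D,\tau)$, where $D$ is a central simple $E$-algebra of degree $3$ with a unitary involution. The two simple roots are exchanged. The algebra $A_{\Delta,F}$ is split, because $\omega_1+\omega_2$ lies in the root lattice. The representation $\RR^\Delta$ is the sum of the trivial and the sign representation. Hence
\[
K(G)\simeq K(F)\ \oplus\ \Sigma K(D)\ \oplus\ \Sigma\cofib\bigl(K(E)\to K(F)\bigr),
\]
where the last map is the transfer.
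\end{example}

\subsection{Applications}

We return to a general reductive group and the notation of Construction \ref{con:res}. Let $H=\Gal(E/L)$. The group $(Z^*)^H$ classifies the $\widetilde G$-equivariant line bundles on $G_L$. The group $\widetilde G_L$ has character group $(\ZZ^I)^H$ and trivial Picard group. The exact sequence relating characters and Picard groups therefore gives
\begin{equation}\label{eq:Pic}
\Pic(G_L)\cong\operatorname{coker}\bigl((\ZZ^I)^H\to(Z^*)^H\bigr);
\end{equation}
see \cite[\S6]{Sa}. For an $H$-stable set $J\subseteq N$, let $\cL_J$ be the line bundle given by $\omega_J$. Let $d_{J,L}$ be the $L$-dimension of the simple $A_{J,L}$-module.

\begin{cor}\label{cor:K0}
The pushforward map
\[
\bigoplus_{F\subseteq L\subseteq E}\ZZ[\Pic(G_L)]\to K_0(G)
\]
is surjective. Its kernel is generated by the elements
\[
[\cL_{L'}]_{L'}-[L':L]\,[\cL]_L\qquad\text{and}\qquad d_{J,L}\bigl([\cL\otimes\cL_J]_L-[\cL]_L\bigr),
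\]
for $F$-embeddings $L\to L'$ and $\Gal(E/L)$-orbits $J\subseteq\Delta$.
\end{cor}

\begin{proof}
The spectra in \eqref{eq:hat} are connective, so $K_0(G)$ is the colimit of the groups $K_0(A(O,S))$ over $\widehat\cJ$. Call the objects with $S=\emptyset$ vertices. Every object maps to a vertex. So the colimit has one generator $[\chi]_L$ for each $L$ and each $\chi\in(Z^*)^{\Gal(E/L)}$, and the relations say that any two maps from an object to vertices agree. The generator $[\chi]_L$ maps to the pushforward of the line bundle given by $\chi$.

Maps between vertices give the first family of relations. Any map from $(O,S,\chi)$ to a vertex factors through a vertex $(O,\emptyset,\chi+\omega_P)$. Thus the remaining relations are
\[
d_{S,L}\,[\chi+\omega_P]_L=d_{S,L}\,[\chi]_L
\]
for $\Gal(E/L)$-stable sets $P\subseteq S\subseteq N$.

Since $d_{J,L}$ divides $d_{S,L}$ for $J\subseteq S$, these follow from the cases where $P=S=J$ is a single orbit. For $J\subseteq I$ we have $d_{J,L}=1$, and by \eqref{eq:Pic} these relations replace $(Z^*)^{\Gal(E/L)}$ by $\Pic(G_L)$. The orbits $J\subseteq\Delta$ give the second family.
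\end{proof}

\begin{example}
Let $\operatorname{char}F\ne2$. Let $q$ be a nondegenerate quadratic form of dimension at least $3$, which has odd dimension or nontrivial discriminant. For $G=\mathrm{SO}(q)$ we have $\Pic(G_L)=\ZZ/2$ for all $L$. The line bundle $\cL_J$ is nontrivial exactly when $J$ consists of a single spin or half-spin weight. Corollary \ref{cor:K0} gives
\[
K_0(\mathrm{SO}(q))\cong\ZZ\oplus\ZZ/d,
\]
where $d$ is the $F$-dimension of the simple module over the even Clifford algebra. For the compact real group $\mathrm{SO}(3)$ this is $\ZZ\oplus\ZZ/4$, in agreement with $KO^0(\RR P^3)$.
\end{example}

Corollary \ref{cor:compare} also applies to homogeneous varieties, with or without rational points. Projective homogeneous varieties were treated by Panin \cite{Pa94}, and certain quotients by subgroups of maximal rank by Ananyevskiy \cite{An}.

\begin{cor}
Let $X$ be a smooth variety on which $G$ acts transitively over an algebraic closure of $F$. Then
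\[
K(X)\simeq\colim_{(O,S)\in\cJ}\ \bigoplus_M K(\End M),
\]
where $M$ runs over the simple objects of $\cC^1_X(O,S)$, formed with respect to $\widetilde G$. Each $\End M$ is a finite-dimensional division algebra over $F$.
\end{cor}

\begin{proof}
Equivariant coherent sheaves on $X$ are vector bundles, and a morphism between them is determined by one geometric fiber. So $\cC^1_X(O,S)$ is a category of finite length with finite-dimensional morphism spaces. Apply d\'evissage and Corollary \ref{cor:compare}.
\end{proof}

Finally, the mirror formula extends from fields to regular bases. This proves Bass's finite generation conjecture for reductive group schemes over number rings.

\begin{cor}\label{cor:base}
Let $B$ be a connected, separated, regular noetherian scheme and $G$ a reductive group scheme over $B$. Let $B'\to B$ be a connected finite \'etale Galois cover, with group $\Gamma$, which trivializes the based root datum of $G$. Then Theorem \ref{A} and Corollary \ref{cor:filtration} hold for $G$, where the $A(O,S)$ are now Azumaya algebras over the intermediate covers.

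In particular, suppose that $B$ is open in the spectrum of the ring of integers of a number field. Then $K_n(G)$ is finitely generated for every $n$.
\end{cor}

\begin{proof}
Such a cover exists because $B$ is normal \cite[X, 5.16]{SGA3}. \'Etale locally on $B$, the modules $V_i$ are locally free, commute with base change, and have only scalar endomorphisms \cite[II.4, II.8 and II.B]{Ja}. So the algebras $A(O,S)$ and Construction \ref{con:res} make sense over $B$. For every noetherian $B$-scheme $Y$ we obtain the map
\[
\colim_{\widehat\cJ}K'(Y;A(O,S))\simeq\colim_\cJ K\cC^1_{G\times_BY}\longrightarrow K'(G\times_BY).
\]
Both sides satisfy localization and nil-invariance in $Y$, and commute with filtered limits along affine open immersions \cite{Qu}. By noetherian induction, it suffices to prove that the map is an equivalence when $Y$ is the spectrum of a field $\kappa$.

Let $D\subseteq\Gamma$ be a decomposition group at $\kappa$. The category $\cC^1_{G_\kappa}(O,S)$ decomposes according to the orbits in $O\times\Gamma/D$. As in Lemma \ref{lem:induced}, the diagram is left Kan extended from the category $\cJ$ formed with $D$. The claim is then Corollary \ref{cor:compare} over $\kappa$. The identification of the colimit with the coend, and its filtration, depend only on the root datum and are unchanged.

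For the last statement, $K(G)$ is built from finitely many spectra $K(A(O,S))$ by Corollary \ref{cor:filtration}. The $K$-groups of maximal orders in semisimple algebras over number fields are finitely generated \cite{Ku}. By localization, they remain so after inverting finitely many primes.
\end{proof}

\end{document}
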